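\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\title[Ground states of the charged Bose gas]{The two-component charged Bose gas:\\ binding and existence of ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

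\begin{abstract}
We prove that $n$ positive and $n$ negative bosons of equal mass, interacting through Coulomb forces in $\R^3$, form a bound state for every $n$. The same holds when the ratio of the two masses lies in a neighbourhood of one which does not depend on $n$. For equal masses and a large total number $N$ of particles, we also find the ionisation energy to leading order and show that all ions of net charge at most $cN^{1/5}$ are stable. As an application, we obtain the existence of polyexcitons in an effective mass model with many valleys.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{Ground states for charged bosons}

A gas of positively and negatively charged bosons is the standard example showing that the stability of ordinary matter rests on the Pauli principle~\cite{Dyson-67,LieSei-10}. With few particles, the same Hamiltonian describes the positronium ion and molecule~\cite{Wheeler-46,HylOre-47}, as well as complexes of electrons and holes in semiconductors~\cite{WanKit-72,Katow-17}. Its ground state \emph{energy} has been studied in great detail. Much less is known about whether this energy belongs to a bound state, or to several clusters infinitely far apart. We begin by recalling the model.

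We consider $N=a+b$ particles in $\R^3$, with charges $\sigma_1=\cdots=\sigma_a=1$ and $\sigma_{a+1}=\cdots=\sigma_N=-1$. Particles of the same charge have the same mass. In suitable units the Hamiltonian is
\begin{equation}
H^\theta_{a,b}=-\sum_{i=1}^N\frac{1+\theta\sigma_i}{2}\,\Delta_{x_i}+\sum_{1\leq i<j\leq N}\frac{\sigma_i\sigma_j}{|x_i-x_j|},\qquad -1<\theta<1,
\label{eq:H}
\end{equation}
where $(1+\theta)/(1-\theta)$ is the ratio of the two masses. We let it act on the whole of $L^2(\R^{3N})$ and set
\begin{equation}
\boxed{E_\theta(a,b):=\inf\operatorname{spec}H^\theta_{a,b},\qquad E_\theta(n):=E_\theta(n,n),}
\end{equation}
with $E_\theta(0)=0$. Imposing Bose symmetry within each species does not change this number. We omit $\theta$ from the notation for the energies when $\theta=0$, that is, for equal masses. For instance, $E(1)=-1/4$.

Dyson~\cite{Dyson-67} discovered that the energy is not extensive, and conjectured that
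\begin{equation}
\min_{a+b=N}E(a,b)=-AN^{\frac75}+o\big(N^{\frac75}\big)
\label{eq:Dyson}
\end{equation}
for a constant $A>0$ given by an explicit nonlinear variational problem. The lower bound
\begin{equation}
E(a,b)\geq -C_0\,(a+b)^{\frac75}\qquad\text{for all $a,b\geq0$}
\label{eq:CLY}
\end{equation}
is due to Conlon, Lieb and Yau~\cite{ConLieYau-88}. Formula~\eqref{eq:Dyson} was proved by Lieb and Solovej~\cite{LieSol-04} (lower bound) and by Solovej~\cite{Solovej-06} (upper bound).

Since~\eqref{eq:H} is translation-invariant, one has to remove the centre of mass before looking for eigenfunctions. For $N\geq2$, the HVZ theorem~\cite[Thm.~XIII.17]{ReeSim4} says that the essential spectrum of the resulting operator starts at
\begin{equation}
\Sigma_\theta(a,b):=\min\Big\{E_\theta(a',b')+E_\theta(a-a',b-b')\Big\}\geq E_\theta(a,b),
\label{eq:HVZ}
\end{equation}
where the minimum runs over all splittings into two non-empty clusters.

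\begin{definition}[Stability]
The system $(a,b)$ is \emph{stable} if the binding inequality $E_\theta(a,b)<\Sigma_\theta(a,b)$ holds. By convention, a single particle is stable.
\end{definition}

For a stable system with $N\geq2$, $E_\theta(a,b)$ is an isolated eigenvalue in the centre of mass frame. It is simple and has a positive eigenfunction~\cite[Sec.~XIII.12]{ReeSim4}, which is therefore symmetric within each species. We call this function the \emph{ground state}.

\subsection{The neutral case: main results}

In their review on the stability of few-charge systems, Armour, Richard and Varga~\cite[Sec.~VIII]{ArmRicVar-05} ask which systems $(a,b)$ have bound states. They expect that bosonic ones do when $|a-b|$ is zero or small. The central case is the following.

\begin{conjecture}[Binding of neutral systems]\label{conj}
For equal masses, the system $(n,n)$ is stable for every $n\geq1$.
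\end{conjecture}

The case $n=1$ is the hydrogen problem. The case $n=2$ was raised by Wheeler~\cite{Wheeler-46} and settled by Hylleraas and Ore~\cite{HylOre-47}, whose explicit trial function gives
\begin{equation}
E(2)\leq-0.504<-\frac12=2E(1).
\label{eq:HO}
\end{equation}
Stability of $(2,2)$ is also known for all mass ratios~\cite{Richard-94}. For the next few particle numbers there are numerical calculations~\cite{VarSuz-95,ArmRicVar-05}. These give upper bounds on the energy, whereas a proof of stability also needs lower bounds on the energies of all the fragments. At the other end, the superlinear growth found by Dyson forces infinitely many neutral systems to be stable (see Lemma~\ref{lem:clusters} below), without saying which ones. Formula~\eqref{eq:Dyson} does not decide the question even for large $n$, since its error term is far larger than the energy of one atom. We are not aware of an earlier proof of stability for any prescribed $n\geq3$.

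Our first theorem proves Conjecture~\ref{conj}.

\begin{theorem}[Binding for equal masses]\label{thm:equal}
Let $\theta=0$. The system $(n,n)$ is stable for every $n\geq1$. The sequence $n\mapsto E(n)$ is concave, and $E(n)=\min_{a+b=2n}E(a,b)$. For $n\geq2$, the energy
$$B_n:=E(n-1)+E(1)-E(n)$$
needed to detach one atom is non-decreasing in $n$, and
\begin{equation}
\boxed{0.002\leq\frac{B_n}2\leq\Sigma(n,n)-E(n)\leq B_n.}
\label{eq:gap}
\end{equation}
\end{theorem}

The proof uses the symmetry under charge conjugation, which is lost as soon as $\theta\neq0$. By continuity each system $(n,n)$ remains stable for small $\theta$, but this argument gives a range of $\theta$ which shrinks as $n$ grows. Our second theorem provides a range valid for all $n$.

\begin{theorem}[Binding for nearly equal masses]\label{thm:near}
There is a $\theta_0>0$ such that the system $(n,n)$ is stable for all $n\geq1$ and all $|\theta|\leq\theta_0$.
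\end{theorem}

For an arbitrary mass ratio we do not reach all $n$. We obtain the following partial result.

\begin{theorem}[Binding for arbitrary masses]\label{thm:all}
Let $-1<\theta<1$. There are $c,C>0$ such that, for every large enough integer $L$, one can find $n\in[L,CL]$ for which all the systems $(k,k)$ with $n\leq k\leq(1+c)n$ are stable.

If in addition $n^{-7/5}E_\theta(n)$ converges as $n\to\infty$, then $(n,n)$ is stable for all large enough $n$.
\end{theorem}

\subsection{Comments and ideas of proof}

All our arguments compare a system with one in which some particles have been duplicated. None of them requires knowing what the ground state looks like.

For equal masses we write the Coulomb interaction as an average over an imaginary Gaussian potential. This is the sine-Gordon transformation~\cite{Siegert-60}, which was applied to charge-symmetric quantum gases by Fr\"ohlich and Park~\cite{FroPar-78}. Once the potential is fixed, the particles are independent. Each positive particle contributes the same complex factor $z$ to the partition function, and each negative one contributes $\overline z$. The neutral partition functions are thus the moments of the non-negative random variable $|z|^2$, and this makes the energy concave. In other words, \textbf{the attraction between two atoms in~\eqref{eq:HO} is enough to bind any number of them}. The use of an auxiliary field together with H\"older's inequality to compare energies at different particle numbers is not new. The closest work we know is Lee's spectral convexity theorem~\cite{Lee-07}, for fermions with many components and an attractive interaction.

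For unequal masses the two factors are no longer conjugate, and we duplicate particles directly in a trial state. We view the square of the wave function as a probability density, fix the positions of some of the particles, and draw a second, conditionally independent copy of others. The kinetic energy of the new state can be computed exactly, by the classical additivity of the Fisher information. The only error is the Coulomb repulsion between the copies. To estimate it we reverse all the charges in one copy. The repulsion then becomes an attraction, which is limited by~\eqref{eq:CLY}. (Charges of subsystems are also reversed in~\cite[Sec.~4]{LieSol-04}, for another purpose.) The outcome is the inequality
$$E_\theta(n+1)-E_\theta(n)\leq\frac{E_\theta(n)-E_\theta(n-m)}{m}+C(mn)^{\frac15}.$$
Taking $m$ to be a small fraction of $n$, we can estimate the gain from adding \emph{one} atom using only rough information on the leading order of the energy.

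\begin{remark}[What remains open]\rm
Our constant $\theta_0$ is not explicit, because it depends on the rate of convergence in~\eqref{eq:Dyson}. We expect all neutral systems to be stable for all masses. The assumption in the second part of Theorem~\ref{thm:all} is the analogue of Dyson's formula. An extension of~\eqref{eq:Dyson} to unequal masses is mentioned in~\cite[proof of Thm.~10]{ReuSolStu-26}. We have not checked that it gives this assumption, and we do not use it.\qed
\end{remark}

\subsection{The large--$N$ limit}

We return to equal masses and introduce the \emph{ionisation energy}
$$I(a,b):=E(a-1,b)-E(a,b).$$
Our last theorem says that Dyson's formula can be differentiated in $N$, and that large systems can carry a large net charge.

\begin{theorem}[Ionisation energy and stability of ions]\label{thm:ions}
Let $\theta=0$. With the constant $A$ of~\eqref{eq:Dyson}, we have
\begin{equation}
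\boxed{\lim_{n\to\infty}\frac{I(n,n)}{(2n)^{2/5}}=\lim_{n\to\infty}\frac{\Sigma(n,n)-E(n)}{(2n)^{2/5}}=\frac75A.}
\label{eq:ionisation}
\end{equation}
In addition, there are $c>0$ and $N_0$ such that $(a,b)$ is stable whenever
$$N=a+b\geq N_0\qquad\text{and}\qquad|a-b|\leq cN^{\frac15}.$$
\end{theorem}

The power $1/5$ is the one suggested by Dyson's picture. The gas forms a droplet of radius $N^{-1/5}$, so that a net charge $Q$ creates a potential of order $QN^{1/5}$. This competes with~\eqref{eq:ionisation} when $Q$ is of order $N^{1/5}$. We do not prove that ions of larger charge are unstable, and we say nothing about ions with fewer than $N_0$ particles.

\section{Proof of Theorems~\ref{thm:equal}, \ref{thm:near}, \ref{thm:all} and~\ref{thm:ions}}

\subsection{Formulation via probability densities}

We call a probability density $P>0$ on $\R^{3N}$ \emph{admissible} if $\log P$ is Lipschitz. Then $\sqrt P\in H^1(\R^{3N})$, and all the Coulomb terms are integrable by Hardy's inequality. Integrating the bound $P(X+h)\leq\re^{C|h|}P(X)$ over some of the variables, we see that the marginals of $P$ are admissible. So are its conditional densities. The energy of the wave function $\sqrt P$ is
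$$\boxed{\cE_\theta(P):=T_\theta(P)+V(P),}$$
where
$$T_\theta(P):=\sum_{i=1}^N\frac{1+\theta\sigma_i}{8}\int|\nabla_i\log P|^2\,P,\qquad V(P):=\sum_{i<j}\int\frac{\sigma_i\sigma_j}{|x_i-x_j|}\,P.$$
We say that $P$ is \emph{symmetric} if it is invariant under the permutations of particles of the same charge.

\begin{lemma}[Properties of the energy]\label{lem:basic}
Let $-1<\theta<1$.
\begin{enumerate}
\item[(i)] $E_\theta(a,b)$ is the infimum of $\cE_\theta$ over symmetric admissible densities.
\item[(ii)] We have $E_\theta(a+a',b+b')\leq E_\theta(a,b)+E_\theta(a',b')$. In particular, $E_\theta$ is non-positive and non-increasing in each variable.
\item[(iii)] We have
$$\frac{E(a,b)}{1-|\theta|}\leq E_\theta(a,b)\leq\frac{E(a,b)}{1+|\theta|}.$$
\item[(iv)] If $P$ is admissible and $\cE_\theta(P)\leq0$, then $T_\theta(P)\leq4|E_\theta(a,b)|$.
\item[(v)] For every admissible $P$, every choice of the charges $\sigma_i=\pm1$ and every $t>0$,
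$$V(P)\geq-t\,T_0(P)-C_0\,t^{-1}N^{\frac75}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The functional $\cE_\theta$ is convex on the densities with $\sqrt P\in H^1$, see~\cite[Thm.~7.8]{LieLos-01}. Let $\Psi\in C_c^\infty(\R^{3N})$ be real and normalised, and let $G$ be the probability density proportional to $\exp(-\sum_i|x_i|)$. For $0<s<1$ the density $(1-s)\Psi^2+sG$ is admissible, and its energy is at most $(1-s)\langle\Psi,H^\theta_{a,b}\Psi\rangle+s\,\cE_\theta(G)$. Averaging over permutations preserves admissibility and does not raise the energy. Letting $s\to0$ gives \textit{(i)}.

For \textit{(ii)} we take the product of two compactly supported trial functions and move them apart. The consequences follow from $E_\theta(1,0)=E_\theta(0,1)=0$.

By dilation, $\inf(t\,T_\theta+V)=E_\theta(a,b)/t$ for every $t>0$. Together with $(1-|\theta|)T_0\leq T_\theta\leq(1+|\theta|)T_0$, this gives \textit{(iii)}. With $t=1/2$ it gives $\cE_\theta(P)\geq T_\theta(P)/2+2E_\theta(a,b)$, hence \textit{(iv)}. With $\theta=0$ and~\eqref{eq:CLY} it gives \textit{(v)}.
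\end{proof}

\subsection{Binding inequalities and decomposition into clusters}

From now on we use the notation
$$f_\theta(n):=-E_\theta(n)>0,\qquad n\geq1.$$
The next lemma is the well-known fact that oppositely charged clusters always bind. The argument goes back to Zhislin~\cite{Zhislin-60}.

\begin{lemma}[Clusters of an unstable system]\label{lem:clusters}
Let $a\geq b$, $a+b\geq2$, and assume that $(a,b)$ is not stable. Then it can be split into $J\geq2$ non-empty clusters $(a_j,b_j)$ such that
$$E_\theta(a,b)=\sum_{j=1}^JE_\theta(a_j,b_j)\qquad\text{and}\qquad a_j\geq b_j\quad\text{for all $j$}.$$
In particular, $(n,n)$ is stable as soon as
\begin{equation}
\frac{f_\theta(k)}{k}<\frac{f_\theta(n)}{n}\qquad\text{for all $1\leq k<n$}.
\label{eq:record}
\end{equation}
\end{lemma}

\begin{proof}
An unstable system can be split in two at no cost in energy. We repeat this until all the clusters are stable. Suppose that two of them have net charges $Q$ and $Q'$ with $QQ'<0$. Let $\psi,\psi'$ be their normalised ground states (equal to $1$ for a single particle) and $e,e'$ their energies. Let $R$ be the vector joining their centres of mass, and fix a normalised real radial function $\chi\in C_c^\infty(\R^3)$.

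For the union of the two clusters, in its centre of mass frame, we use the trial function $\psi\,\psi'\,\lambda^{-3/2}\chi(R/\lambda)$. Its energy equals
$$e+e'+\frac{C}{\lambda^2}+\frac1\lambda\sum_{i,j}\sigma_i\sigma'_j\int W\Big(\frac{y_i-y'_j}{\lambda}\Big)\,\psi^2(\psi')^2,\qquad W:=\chi^2\ast\frac1{|\cdot|}.$$
Here $y_i$ and $y'_j$ are the positions of the particles relative to the centre of mass of their own cluster. The function $W$ is bounded and continuous, so the sum tends to $QQ'\,W(0)<0$ as $\lambda\to\infty$. Merging the two clusters therefore lowers the energy strictly, which contradicts Lemma~\ref{lem:basic}\,\textit{(ii)}. Hence no two clusters have opposite charges. Since $a\geq b$, all the charges are non-negative.

If $a=b=n$, all the clusters must be neutral. Then $f_\theta(n)=\sum_jf_\theta(a_j)$ with $\sum_ja_j=n$, which is excluded by~\eqref{eq:record}.
\end{proof}

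\subsection{Concavity for equal masses}

\begin{proposition}[Comparison with neutral systems]\label{prop:concave}
Let $\theta=0$. For all non-negative integers with $a+b=k+l$, we have
\begin{equation}
\boxed{2E(a,b)\geq E(k)+E(l).}
\label{eq:CS}
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $N=a+b\geq1$.

\subsubsection*{Step 1: Regularisation.}
For $\eps>0$ let
$$v_\eps(x):=\frac1{\sqrt{|x|^2+\eps^2}}=\frac2{\sqrt\pi}\int_0^\infty\re^{-s^2(|x|^2+\eps^2)}\,\rd s.$$
This function is bounded, uniformly continuous and of positive type. Let $H_\eps$ be the operator $H^0_{a,b}$ with $|x|^{-1}$ replaced by $v_\eps$, and let $E^\eps(a,b)$ be the bottom of its spectrum. By scaling, $\||x|^{-1}-v_\eps\|_{L^2(\R^3)}=C\sqrt\eps$. The Sobolev inequality then gives
$$\pm\big(H^0_{a,b}-H_\eps\big)\leq C_N\sqrt\eps\,(1-\Delta)$$
in the sense of forms. Hence $E^\eps(a,b)\to E(a,b)$ as $\eps\to0$, and it suffices to prove~\eqref{eq:CS} for $E^\eps$.

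\subsubsection*{Step 2: Partition functions.}
Let $g$ be a normalised positive Gaussian in $L^2(\R^3)$ and
$$Z_\beta(a,b):=\big\langle g^{\otimes N},\re^{-\beta H_\eps}g^{\otimes N}\big\rangle,\qquad Z_\beta(0,0):=1.$$
We have $Z_\beta(a,b)\leq\re^{-\beta E^\eps(a,b)}$. Conversely, a normalised $\Psi\in C_c^\infty(\R^{3N})$ satisfies $|\Psi|\leq C_\Psi\,g^{\otimes N}$. Since $\re^{-\beta H_\eps}$ has a positive kernel, Jensen's inequality yields
$$C_\Psi^2\,Z_\beta(a,b)\geq\langle\Psi,\re^{-\beta H_\eps}\Psi\rangle\geq\re^{-\beta\langle\Psi,H_\eps\Psi\rangle}.$$
Therefore
\begin{equation}
E^\eps(a,b)=-\lim_{\beta\to\infty}\frac{\log Z_\beta(a,b)}{\beta}.
\label{eq:limit_beta}
\end{equation}

\subsubsection*{Step 3: Gaussian representation.}
Let $\mathbb W_x$ be the law of Brownian motion started at $x$. On the space $\Omega=C([0,\beta],\R^3)$ we introduce the finite measure and the kernel
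$$\rd\mu(\omega):=\int_{\R^3}g(\omega_0)\,g(\omega_\beta)\,\rd\mathbb W_x(\omega)\,\rd x,\qquad K(\omega,\omega'):=\int_0^\beta v_\eps(\omega_t-\omega'_t)\,\rd t.$$
By the Feynman-Kac formula,
$$Z_\beta(a,b)=\int_{\Omega^N}\exp\Big(-\sum_{i<j}\sigma_i\sigma_jK(\omega^i,\omega^j)\Big)\,\rd\mu(\omega^1)\cdots\rd\mu(\omega^N).$$
The same measure $\mu$ appears for both species because the masses are equal.

The kernel $K$ is continuous and positive semi-definite on the separable space $\Omega$, with $K(\omega,\omega)=\beta/\eps$. It is thus the covariance of a centred real Gaussian process $(\varphi(\omega))_{\omega\in\Omega}$, which can be chosen jointly measurable. We have
$$\bE\exp\Big(\ri\sum_{i=1}^N\sigma_i\varphi(\omega^i)\Big)=\exp\Big(-\frac{N\beta}{2\eps}-\sum_{i<j}\sigma_i\sigma_jK(\omega^i,\omega^j)\Big).$$
Fubini's theorem now gives
$$Z_\beta(a,b)=\bE\big[z^a\,\overline z^{\,b}\big],\qquad z:=\re^{\frac\beta{2\eps}}\int_\Omega\re^{\ri\varphi(\omega)}\,\rd\mu(\omega).$$
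The bounded random variable $z$ does not depend on $a$ and $b$. By the Cauchy-Schwarz inequality,
$$Z_\beta(a,b)^2\leq\Big(\bE\big[|z|^k|z|^l\big]\Big)^2\leq\bE\big[|z|^{2k}\big]\,\bE\big[|z|^{2l}\big]=Z_\beta(k,k)\,Z_\beta(l,l).$$
We conclude using~\eqref{eq:limit_beta}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:equal}}

The choice $a=b=n$, $k=n-1$, $l=n+1$ in~\eqref{eq:CS} shows that $E(n)$ is concave. Together with~\eqref{eq:HO}, this means that the increments $\delta_n:=E(n-1)-E(n)$ satisfy
\begin{equation}
\delta_1=\frac14,\qquad\delta_1+0.004\leq\delta_2\leq\delta_3\leq\cdots.
\label{eq:delta}
\end{equation}
Hence $B_n=\delta_n-\delta_1$ is non-decreasing, and at least $0.004$ for $n\geq2$.

Let $\ell$ be the function on $\R_+$ which satisfies $\ell(2n)=E(n)$ and is affine between consecutive even integers. It is concave. Choosing $k=\lfloor(a+b)/2\rfloor$ and $l=\lceil(a+b)/2\rceil$ in~\eqref{eq:CS}, we find
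\begin{equation}
E(a,b)\geq\ell(a+b)\qquad\text{for all $a,b\geq0$}.
\label{eq:ell}
\end{equation}
In particular, $E(n)=\min_{a+b=2n}E(a,b)$.

Now let $n\geq2$ and split $(n,n)$ into two clusters with $j$ and $2n-j$ particles, where $1\leq j\leq2n-1$. By~\eqref{eq:ell}, the sum of their energies is at least $\ell(j)+\ell(2n-j)$. This expression is concave in $j$ and symmetric about $j=n$, so it is smallest at $j=1$. Thus
$$\Sigma(n,n)\geq\ell(1)+\ell(2n-1)=\frac{E(1)+E(n-1)+E(n)}2=E(n)+\frac{B_n}2.$$
The upper bound in~\eqref{eq:gap} comes from the splitting into $(n-1,n-1)$ and $(1,1)$. Finally, $E(1)<0=\Sigma(1,1)$. All the neutral systems are therefore stable.\qed

\medskip

We record two consequences. Since the minimum in~\eqref{eq:Dyson} is attained at the neutral system when $N$ is even, we have
\begin{equation}
f_0(n)\underset{n\to\infty}\sim A\,(2n)^{\frac75}.
\label{eq:Dyson_neutral}
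\end{equation}
By Lemma~\ref{lem:basic}\,\textit{(iii)} there are then $c_1,C_1>0$ such that
\begin{equation}
c_1\,n^{\frac75}\leq f_\theta(n)\leq C_1\,n^{\frac75}\qquad\text{for all $n\geq1$}.
\label{eq:crude}
\end{equation}
Here and in the next subsection the constants may depend on $\theta$, but they can be chosen independent of $\theta$ for $|\theta|\leq1/2$.

\subsection{Adding particles by duplication}

For two charge densities on $\R^3$ we write
$$D(\nu,\nu'):=\iint_{\R^3\times\R^3}\frac{\nu(x)\,\nu'(y)}{|x-y|}\,\rd x\,\rd y.$$
In the following lemma, $Y$, $X$ and $X'$ denote the positions of three disjoint groups of particles.

\begin{lemma}[Gluing along a common marginal]\label{lem:glue}
Let $P(Y,X)$ and $P'(Y,X')$ be admissible densities with the same marginal $M(Y)$. Then
$$\widetilde P(Y,X,X'):=\frac{P(Y,X)\,P'(Y,X')}{M(Y)}$$
is an admissible density, and
\begin{equation}
\cE_\theta(\widetilde P)=\cE_\theta(P)+\cE_\theta(P')-\cE_\theta(M)+\int D(\nu_Y,\nu'_Y)\,M(Y)\,\rd Y.
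\label{eq:glue}
\end{equation}
Here $\nu_Y$ and $\nu'_Y$ are the mean charge densities of the groups $X$ and $X'$, conditionally on $Y$.
\end{lemma}

\begin{proof}
Write $\widetilde P=Mpp'$ with the conditional densities $p=P/M$ and $p'=P'/M$. This is an admissible density with marginals $P$ and $P'$. Under it, $X$ and $X'$ are independent conditionally on $Y$.

For a particle $i$ of the group $Y$ we have
$$\nabla_i\log\widetilde P=\nabla_i\log M+\nabla_i\log p+\nabla_i\log p'.$$
The last two terms have conditional mean zero given $Y$. Indeed,
$$\int(\nabla_i\log p)\,p\,\rd X=\nabla_i\int p\,\rd X=0$$
for almost every $Y$, the differentiation being justified by $|\nabla_ip|\leq Cp$. These two terms are also conditionally independent. The three terms are therefore orthogonal in $L^2(\widetilde P)$, which gives
$$\int|\nabla_i\log\widetilde P|^2\widetilde P=\int|\nabla_i\log P|^2P+\int|\nabla_i\log P'|^2P'-\int|\nabla_i\log M|^2M.$$
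For a particle of $X$ we simply have $\nabla_i\log\widetilde P=\nabla_i\log P$, and similarly for $X'$. Hence $T_\theta(\widetilde P)=T_\theta(P)+T_\theta(P')-T_\theta(M)$.

Finally, $V(P)+V(P')-V(M)$ counts every pair of particles once, except for the pairs with one particle in $X$ and the other in $X'$. By conditional independence, these give the last term in~\eqref{eq:glue}.
\end{proof}

We first duplicate a single particle.

\begin{lemma}[Adding one particle]\label{lem:one}
Let $\theta=0$ and $a,b\geq1$. Then
$$I(a+1,b)\geq I(a,b)-\left(\frac{8|E(a,b)|}{a}\right)^{\frac12}.$$
\end{lemma}

\begin{proof}
Since $E(a,b)<0$, we can take a symmetric admissible density $P$ for $(a,b)$ with $\cE_0(P)\leq0$. Let $Y=(x_2,\dots,x_N)$ and let $\rho_Y$ be the conditional density of $x_1$. We glue $P$ with itself along $Y$. The marginal has energy at least $E(a-1,b)$, so
$$E(a+1,b)\leq2\cE_0(P)-E(a-1,b)+\bE\,D(\rho_Y,\rho_Y),$$
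where $\bE$ is now the average over $Y$. The inequality $\int|u(x)|^2|x-y|^{-1}\rd x\leq\|u\|_{L^2}\|\nabla u\|_{L^2}$ gives $D(\rho_Y,\rho_Y)\leq\|\nabla\sqrt{\rho_Y}\|_{L^2}$. By symmetry and Lemma~\ref{lem:basic}\,\textit{(iv)},
$$\bE\,\|\nabla\sqrt{\rho_Y}\|_{L^2}^2=\int|\nabla_1\sqrt P|^2\leq\frac{2T_0(P)}a\leq\frac{8|E(a,b)|}a.$$
It remains to use the Cauchy-Schwarz inequality and to let $\cE_0(P)$ tend to $E(a,b)$.
\end{proof}

Next we duplicate a neutral pair, and we condition on only part of the other particles. This is the main step in the proofs of Theorems~\ref{thm:near} and~\ref{thm:all}.

\begin{proposition}[Adding one neutral pair]\label{prop:pair}
Let $-1<\theta<1$. There is a constant $C_2$ such that, for all $1\leq m<n$,
\begin{equation}
\boxed{E_\theta(n+1)-E_\theta(n)\leq\frac{E_\theta(n)-E_\theta(n-m)}{m}+C_2\,(mn)^{\frac15}.}
\label{eq:pair}
\end{equation}
\end{proposition}

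\begin{proof}
Let $P$ be a symmetric admissible density for $(n,n)$ with $\cE_\theta(P)\leq0$. By Lemma~\ref{lem:basic}\,\textit{(iv)} and~\eqref{eq:crude},
\begin{equation}
V(P)\leq0\qquad\text{and}\qquad T_0(P)\leq Cn^{\frac75}.
\label{eq:apriori}
\end{equation}
We group the particles into the neutral pairs $\xi_j=(x_j,x_{n+j})$ and call $P_k$ the marginal of $P$ on $(\xi_1,\dots,\xi_k)$, so that $P_n=P$.

\subsubsection*{Step 1: Trial states.}
Fix $k$ with $n-m\leq k\leq n-1$. Let $Y=(\xi_1,\dots,\xi_k)$ and $r=n-k$, so that $1\leq r\leq m$. By symmetry, the $r$ remaining pairs all have the same mean charge density $\tau_Y$ conditionally on $Y$. We glue $P$ and $P_{k+1}$ along $Y$. This produces a density for $(n+1,n+1)$, with $\nu_Y=r\tau_Y$ and $\nu'_Y=\tau_Y$ in Lemma~\ref{lem:glue}. Hence
\begin{equation}
E_\theta(n+1)\leq\cE_\theta(P)+\cE_\theta(P_{k+1})-\cE_\theta(P_k)+r\,\bE\,D(\tau_Y,\tau_Y).
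\label{eq:trial}
\end{equation}

\subsubsection*{Step 2: Estimate on the repulsion.}
Let $p_Y$ be the conditional density of the $2r$ remaining particles. Consider the density $p_Y\otimes p_Y$ of $4r$ particles, where \emph{all the charges of the second factor are reversed}. Its Coulomb energy is $2V(p_Y)-r^2D(\tau_Y,\tau_Y)$, and $T_0(p_Y\otimes p_Y)=2T_0(p_Y)$. By Lemma~\ref{lem:basic}\,\textit{(v)} we have, for all $t>0$,
\begin{equation}
r^2D(\tau_Y,\tau_Y)\leq2V(p_Y)+2t\,T_0(p_Y)+C_0\,t^{-1}(4r)^{\frac75}.
\label{eq:reverse}
\end{equation}
We average over $Y$. By symmetry and~\eqref{eq:apriori},
$$\bE\,T_0(p_Y)=\frac rn\,T_0(P)\leq C\,r\,n^{\frac25}.$$
For the Coulomb term, let
$$u:=\int\left(\frac1{|x_1-x_2|}+\frac1{|x_{n+1}-x_{n+2}|}\right)P,\qquad w:=\int\frac{P}{|x_1-x_{n+1}|}.$$
Since $u\geq0$ and $r\leq n$, symmetry gives
$$\bE\,V(p_Y)=r^2\left(\frac{r-1}{2r}\,u-w\right)\leq r^2\left(\frac{n-1}{2n}\,u-w\right)=\frac{r^2}{n^2}\,V(P)\leq0.$$
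Choosing $t=(r/n)^{1/5}$ in~\eqref{eq:reverse}, we obtain
\begin{equation}
r\,\bE\,D(\tau_Y,\tau_Y)\leq C_2\,(rn)^{\frac15}\leq C_2\,(mn)^{\frac15}.
\label{eq:repulsion}
\end{equation}

\subsubsection*{Step 3: Averaging over $k$.}
We insert~\eqref{eq:repulsion} in~\eqref{eq:trial} and average over the $m$ values of $k$. The sum telescopes, and $\cE_\theta(P_{n-m})\geq E_\theta(n-m)$. Therefore
$$E_\theta(n+1)\leq\cE_\theta(P)+\frac{\cE_\theta(P)-E_\theta(n-m)}m+C_2\,(mn)^{\frac15}.$$
Letting $\cE_\theta(P)$ tend to $E_\theta(n)$ proves~\eqref{eq:pair}.
\end{proof}

We will use the proposition in the following form.

\begin{corollary}[Growth of the binding energy per pair]\label{cor:growth}
Let $-1<\theta<1$. There is an $\eta\in(0,1/2)$, which can be taken the same for all $|\theta|\leq1/2$, with the following property. If
\begin{equation}
f_\theta(j)\leq\left(\frac jn\right)^{\frac65}f_\theta(n)\qquad\text{for some integer $j$ with $(1-\eta)n\leq j<n$,}
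\label{eq:criterion}
\end{equation}
then
\begin{equation}
\frac{f_\theta(n+1)}{n+1}>\frac{f_\theta(n)}n.
\label{eq:increase}
\end{equation}
\end{corollary}

\begin{proof}
Let $m=n-j\leq\eta n$. By the mean value theorem,
$$1-\left(\frac jn\right)^{\frac65}\geq\frac65(1-\eta)^{\frac15}\,\frac mn.$$
Using~\eqref{eq:pair} and the lower bound in~\eqref{eq:crude}, we deduce that
$$f_\theta(n+1)-f_\theta(n)\geq\left(\frac65(1-\eta)^{\frac15}-\frac{C_2}{c_1}\,\eta^{\frac15}\right)\frac{f_\theta(n)}n.$$
We choose $\eta$ so small that the factor in parentheses is larger than $1$. This gives~\eqref{eq:increase}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:near}}

By Lemma~\ref{lem:clusters}, it is enough to prove~\eqref{eq:increase} for all $n\geq1$. Let $\eta$ be the constant of Corollary~\ref{cor:growth} for $|\theta|\leq1/2$, and let $j_n=\lceil(1-\eta)n\rceil$. Lemma~\ref{lem:basic}\,\textit{(iii)} gives
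$$\left(\frac n{j_n}\right)^{\frac65}\frac{f_\theta(j_n)}{f_\theta(n)}\leq\frac{1+|\theta|}{1-|\theta|}\,\kappa_n,\qquad\kappa_n:=\left(\frac n{j_n}\right)^{\frac65}\frac{f_0(j_n)}{f_0(n)}.$$
By~\eqref{eq:Dyson_neutral}, $\kappa_n\to(1-\eta)^{1/5}<1$. Hence there are $n_0$ and $\theta_1\in(0,1/2]$ such that~\eqref{eq:criterion}, and therefore~\eqref{eq:increase}, holds for all $n\geq n_0$ and all $|\theta|\leq\theta_1$.

Only the finitely many $n<n_0$ remain. For $\theta=0$, the number $f_0(n)/n$ is the average of $\delta_1,\dots,\delta_n$. By~\eqref{eq:delta} it is strictly smaller than $\delta_{n+1}$, so~\eqref{eq:increase} holds. Each $f_\theta(n)$ is continuous at $\theta=0$ by Lemma~\ref{lem:basic}\,\textit{(iii)}. These finitely many strict inequalities thus persist for $|\theta|\leq\theta_0$, with some $\theta_0\in(0,\theta_1]$.\qed

\subsection{Proof of Theorem~\ref{thm:all}}

Fix $\theta$ and an integer $C\geq(C_1/c_1)^{10}$. Let $n$ be a point where $k^{-13/10}f_\theta(k)$ attains its maximum over $1\leq k\leq CL$. By~\eqref{eq:crude} we have $C_1n^{1/10}\geq c_1(CL)^{1/10}$, so that $L\leq n\leq CL$. By construction,
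\begin{equation}
f_\theta(j)\leq\left(\frac jn\right)^{\frac{13}{10}}f_\theta(n)\qquad\text{for all $1\leq j\leq n$}.
\label{eq:maximum}
\end{equation}
In particular, $n$ satisfies~\eqref{eq:record}.

With $\eta$ as in Corollary~\ref{cor:growth}, choose $c\in(0,\eta/2]$ such that $(1+c)^{12}\leq1+\eta/4$, and let $j=\lceil(1-\eta/2)n\rceil$. For $L$ large enough we have $n/j\geq1+\eta/4$. Let now $n\leq k\leq(1+c)n$. Then $(1-\eta)k\leq j<k$ and $(k/n)^{6/5}\leq(n/j)^{1/10}$. Using~\eqref{eq:maximum} and $f_\theta(n)\leq f_\theta(k)$, we find
$$f_\theta(j)\leq\left(\frac jn\right)^{\frac{13}{10}}f_\theta(k)\leq\left(\frac jk\right)^{\frac65}f_\theta(k).$$
By Corollary~\ref{cor:growth}, $f_\theta(k)/k$ is strictly increasing on this range. Thus every such $k$ satisfies~\eqref{eq:record} in place of $n$, and $(k,k)$ is stable.

Assume finally that $n^{-7/5}f_\theta(n)$ converges. The limit is positive by~\eqref{eq:crude}, so~\eqref{eq:criterion} holds with $j=\lceil(1-\eta)n\rceil$ for all large $n$. The sequence $f_\theta(n)/n$ is then eventually strictly increasing, and it tends to infinity. Hence~\eqref{eq:record} holds for all large $n$.\qed

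\subsection{Proof of Theorem~\ref{thm:ions} on the large--$N$ limit}

\subsubsection*{Step 1: The ionisation energy.}
Since $\delta_n$ is non-decreasing, we have for $1\leq m\leq n$
$$\frac{f_0(n)-f_0(n-m)}m\leq\delta_n\leq\frac{f_0(n+m)-f_0(n)}m,$$
with $f_0(0)=0$. We take $m=\lfloor sn\rfloor$, use~\eqref{eq:Dyson_neutral}, and let first $n\to\infty$ and then $s\to0$. This gives
\begin{equation}
\delta_n\underset{n\to\infty}\sim\frac{14}5A\,(2n)^{\frac25}.
\label{eq:delta_asymptotics}
\end{equation}
From~\eqref{eq:ell} we have $E(n-1,n)\geq\ell(2n-1)=E(n)+\delta_n/2$, that is,
\begin{equation}
I(n,n)\geq\frac{\delta_n}2.
\label{eq:I_lower}
\end{equation}
On the other hand, $E(n,n-1)=E(n-1,n)$ implies $\delta_n=I(n,n-1)+I(n,n)$. By Lemma~\ref{lem:one}, \eqref{eq:CLY} and~\eqref{eq:I_lower}, we obtain for $n\geq2$
$$I(n,n)\leq\delta_n-I(n-1,n-1)+Cn^{\frac15}\leq\delta_n-\frac{\delta_{n-1}}2+Cn^{\frac15}.$$
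Thus $I(n,n)\sim\delta_n/2$. Finally, \eqref{eq:gap} and~\eqref{eq:HVZ} give
$$\frac{\delta_n-\delta_1}2\leq\Sigma(n,n)-E(n)\leq I(n,n),$$
and~\eqref{eq:ionisation} follows.

\subsubsection*{Step 2: The ionisation energy of ions.}
Let $1\leq b\leq a\leq2b$. Starting from~\eqref{eq:I_lower}, we apply Lemma~\ref{lem:one} $a-b$ times. With~\eqref{eq:CLY}, this yields
$$I(a,b)\geq\frac{\delta_b}2-C\,(a-b)\,b^{\frac15}.$$
By~\eqref{eq:delta} and~\eqref{eq:delta_asymptotics}, $b^{-2/5}\delta_b$ is bounded below by a positive constant. So there are $c_2\in(0,1]$ and $c_3>0$ such that
\begin{equation}
I(a,b)\geq c_3\,b^{\frac25}\qquad\text{whenever $b\geq1$ and $0\leq a-b\leq c_2\,b^{\frac15}$}.
\label{eq:I_ions}
\end{equation}

\subsubsection*{Step 3: An unstable ion has one giant cluster.}
Set $c=c_2/2$. Suppose that there is a sequence of unstable systems $(a,b)$ with $N=a+b\to\infty$ and $|a-b|\leq cN^{1/5}$. By charge conjugation we may assume that $a\geq b$. Let $(a_j,b_j)$ be the clusters given by Lemma~\ref{lem:clusters}, and let $N_1=a_1+b_1$ be the size of the largest one.

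For every $s>0$, \eqref{eq:Dyson} provides a constant $C_s$ such that any cluster of $N'$ particles has energy at least $-(A+s)(N')^{7/5}-C_sN'$. Therefore
$$-(A+s)N_1^{\frac25}N-C_sN\leq\sum_jE(a_j,b_j)=E(a,b)\leq E(b)=-\big(A+o(1)\big)N^{\frac75}.$$
Since $s$ is arbitrary, $N_1/N\to1$. Let $k=a-a_1$ and $l=b-b_1$. There is at least one other cluster, and all the clusters have a non-negative charge. Hence
$$k\geq\max(l,1)\qquad\text{and}\qquad k=o(N).$$

\subsubsection*{Step 4: Conclusion.}
We pass from $(a,b)$ to $(a_1,b_1)$ by removing one particle at a time. First we remove a positive particle and then a negative one, and we do this $l$ times. After that we remove $k-l$ positive particles.

Removing a negative particle does not lower the energy. Each of the $k$ positive particles is removed from a system $(a',b')$ with $b'\geq b_1$ and $0\leq a'-b'\leq a-b$. For large $N$ we have $b_1\geq N/3$, hence $a-b\leq c_2\,b_1^{1/5}$ and~\eqref{eq:I_ions} applies. We obtain
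$$c_3\,k\left(\frac N3\right)^{\frac25}\leq E(a_1,b_1)-E(a,b)=-\sum_{j\geq2}E(a_j,b_j)\leq C_0\,(2k)^{\frac75},$$
where the last inequality follows from~\eqref{eq:CLY}. Since $k\geq1$, this forces $k$ to be at least a constant times $N$, which contradicts Step~3.\qed

\section{Application: Polyexcitons in semiconductors with many valleys}

Electrons and holes are fermions, and numerical calculations indicate that with only two spin states and equal masses they do not bind beyond four particles~\cite{VarSuz-95,ArmRicVar-05}. Wang and Kittel~\cite{WanKit-72} proposed that the degeneracy of the bands of a semiconductor should allow bound complexes of more than two excitons, called \emph{polyexcitons}. See~\cite{Katow-17} for a computation of the triexciton in diamond.

We consider the simplest model of this situation, with isotropic effective masses and $q$ internal states (spin and valley) for each species. The Hamiltonian of $n$ excitons is $H^\theta_{n,n}$, acting on
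$$\bigwedge^nL^2(\R^3,\C^q)\otimes\bigwedge^nL^2(\R^3,\C^q).$$

\begin{corollary}[Existence of polyexcitons]
Let $|\theta|\leq\theta_0$, with the constant of Theorem~\ref{thm:near}. For every $q$ and every $1\leq n\leq q$, the bottom of the spectrum of this fermionic Hamiltonian is an isolated eigenvalue in the centre of mass frame. It equals $E_\theta(n)$. For $\theta=0$ and $n\geq2$, its distance to the essential spectrum is at least $B_n/2$.
\end{corollary}

\begin{proof}
The fermionic operator is the restriction to an invariant subspace of finitely many copies of the operator~\eqref{eq:H}. In the centre of mass frame, its spectrum therefore lies in $[E_\theta(n),\infty)$ and its essential spectrum lies in $[\Sigma_\theta(n,n),\infty)$.

By Theorem~\ref{thm:near} we have $E_\theta(n)<\Sigma_\theta(n,n)$, and there is a ground state $\psi$ which is symmetric within each species. Since $n\leq q$, we can choose a non-zero vector $\zeta\in\bigwedge^n\C^q$. Then $\psi\otimes\zeta\otimes\zeta$ is a fermionic eigenfunction with eigenvalue $E_\theta(n)$. The last statement follows from~\eqref{eq:gap}.
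\end{proof}

\end{document}
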